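\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}
\title{The Hitchin-Kobayashi correspondence without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth vector bundles over a compact K\"ahler manifold carry approximate solutions of the Hitchin-Simpson equations with $L^2$-bounded Higgs fields, when the holomorphic structure is itself only approximate and all errors are measured in $L^2$. They are the bundles whose rank and first two integral Chern classes come from a polystable reflexive Higgs sheaf and an effective cycle of codimension two. The proof rests on a compactness theorem for connections that satisfy no differential equation. As a consequence, the infimum of the Yang-Mills energy detects algebraic cycles of codimension two.
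\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge2$, and let $E$ be a smooth Hermitian vector bundle of rank $r\geq 2$ over $M$. The Hitchin-Simpson equations for a unitary connection $A$ and a field $\theta\in\Omega^{1,0}(\operatorname{End}E)$ are
\begin{equation}\label{HS}
F_A^{0,2}=0,\qquad \dbar_A\theta=0,\qquad\theta\wedge\theta=0,\qquad
\I\Lambda_\omega(F_A+[\theta,\theta^*])=\lambda\,\mathrm{Id},
\end{equation}
where $\lambda=2\pi\deg E/(r\operatorname{Vol}M)$. The first three are integrability conditions: they make $(E,\dbar_A,\theta)$ a Higgs bundle. The last is the Hermitian-Einstein equation. A torsion-free Higgs sheaf is stable (semi-stable) if its nonzero $\theta$-invariant subsheaves of smaller rank have smaller (not larger) slope. It is polystable if it is a direct sum of stable ones of the same slope.

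By the theorems of Narasimhan-Seshadri \cite{NS}, Donaldson \cite{D}, Uhlenbeck-Yau \cite{UY}, Hitchin \cite{Hi} and Simpson \cite{Si}, the last equation can be solved on a given Higgs bundle exactly when the bundle is polystable. Bando-Siu \cite{BS} and Biswas-Schumacher \cite{BiS} extended this to reflexive sheaves. Kobayashi \cite{Ko} asked for the corresponding statement about approximate solutions. It is now known that the error in the last equation can be made arbitrarily small exactly when the bundle is semi-stable. This is due to Kobayashi and Jacob \cite{Ja} for $\theta=0$, and to Bruzzo-Gra\~na Otero \cite{BO} and Li-Zhang \cite{LZ} for Higgs bundles; see \cite{LZZ} for sheaves.

All these results start from a holomorphic object. One would also like to use (\ref{HS}) to produce holomorphic objects on a bundle which is only given topologically. For $\theta=0$ the solutions are absolute minima of the Yang-Mills energy, and it has been proposed to construct algebraic cycles by finding such connections; see \cite{Ti}, \cite{Ra} and \cite{St}. Minimization, however, gives at best a sequence for which all the equations hold approximately, and only in $L^2$. In this article we show that this is enough. Set
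\[
\cD(A,\theta)=\int_M|F_A^{0,2}|^2+|\dbar_A\theta|^2+|\theta\wedge\theta|^2
+|\I\Lambda_\omega(F_A+[\theta,\theta^*])-\lambda\,\mathrm{Id}|^2 .
\]
By an {\it approximate Hermitian-Einstein structure on the smooth bundle} $E$ we mean a sequence of smooth pairs $(A_i,\theta_i)$ with $\cD(A_i,\theta_i)\to0$ and $\sup_i\|\theta_i\|_{L^2}<\infty$.

The singular set $S_0$ of a reflexive sheaf $\cE$ has complex codimension at least three. Hence $H^k(M,\Z)=H^k(M\setminus S_0,\Z)$ for $k\le4$, and $c_1(\cE)$, $c_2(\cE)$ are defined as integral classes.

\head{Theorem 1.} {\it The smooth bundle $E$ admits an approximate Hermitian-Einstein structure if and only if there are a polystable reflexive Higgs sheaf $(\cE,\theta)$ of rank $r$ and an effective analytic cycle $Z$ of codimension two, possibly zero, such that
\begin{equation}\label{classes}
c_1(E)=c_1(\cE),\qquad c_2(E)=c_2(\cE)+[Z]\qquad\text{in }H^*(M,\Z).
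\end{equation}
The same equivalence holds with $\theta_i=0$ on one side and $\theta=0$ on the other.}

\medskip

The sheaf and the cycle are obtained as a limit. The higher Chern classes of $E$ play no role in Theorem 1, so the limit need not be isomorphic to $E$ even when it is smooth and $Z=0$. We therefore use linear maps in place of gauge transformations. Let $A$ be a smooth unitary connection on a bundle $E_\infty$ of rank $r$ over an open set $W$. We say that {\it $A_i$ converges to $A$ on $W$} if there are smooth homomorphisms $u_i:E_\infty\to E|_W$ such that, on every compact subset of $W$,
\begin{equation}\label{conv}
\sup|u_i|+\|\nabla u_i\|_{L^4}\le C,\qquad
\|u_i^*u_i-\mathrm{Id}\|_{L^2}+\|\nabla u_i\|_{L^2}\to0 .
\end{equation}
Here $\nabla$ is induced by $A$ and $A_i$. We write $q(A)=\frac1{8\pi^2}\tr(F_A\wedge F_A)$, which represents $c_2-\frac12c_1^2$, and $\|T\|$ for the mass measure of a current $T$.

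\head{Theorem 2.} {\it Let $(A_i,\theta_i)$ be an approximate Hermitian-Einstein structure on $E$. After passing to a subsequence, there are $(\cE,\theta)$ and $Z$ as in Theorem 1, and an admissible Hermitian-Einstein metric on $(\cE,\theta)$ with Chern connection $A$, with the following properties.

{\rm(1)} On $M\setminus(S_0\cup|Z|)$, $A_i$ converges to $A$, and $F_{A_i}-u_iF_Au_i^*$ and $\theta_i-u_i\theta u_i^*$ tend to zero in $L^2_{loc}$.

{\rm(2)} On $M$, $|F_{A_i}|^2dv\to|F_A|^2dv+8\pi^2\|Z\|$ and $q(A_i)\to q(A)+Z$ weakly.}

\medskip

Some bound on $\theta_i$ is needed in Theorem 2, since exact solutions can diverge along $(\cE,t\theta)$. The bound is automatic if $M$ has no holomorphic symmetric differentials (Remark 10).

Put $\Omega=\omega^{n-2}/(n-2)!$. By Chern-Weil theory, every unitary connection satisfies
\[
\|F_A\|_{L^2}^2=\mathcal T(E)+\|\I\Lambda_\omega F_A-\lambda\,\mathrm{Id}\|_{L^2}^2+4\|F_A^{0,2}\|_{L^2}^2,
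\]
where
\[
\mathcal T(E)=8\pi^2\int_M(c_2(E)-\tfrac12c_1(E)^2)\wedge\Omega+r\lambda^2\operatorname{Vol}M .
\]
This is the identity behind the Bogomolov inequality. Theorems 1 and 2 say when the resulting bound is sharp.

\head{Corollary 3.} {\it One has $\inf_A\|F_A\|_{L^2}^2=\mathcal T(E)$ if and only if {\rm(\ref{classes})} holds for a polystable reflexive sheaf $\cE$ of rank $r$ and an effective cycle $Z$. In that case every minimizing sequence subconverges as in Theorem 2. If $M$ is projective, the condition is equivalent to the existence of a semi-stable torsion-free sheaf with the same rank, $c_1$ and $c_2$ as $E$.}

\medskip

For the last statement, a semi-stable sheaf gives $\cE$ as the double dual of its Jordan-H\"older graded sheaf, and $Z$ as the cycle of the quotient. Conversely, starting from $\cE$, take successively the kernels of nonzero maps to $\mathcal O_{Z_j}(k)$, $k\gg0$, where $Z_j$ runs through the components of $Z$ with their multiplicities.

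Now suppose that $[\omega]$ is the class of an ample line bundle. If (\ref{classes}) holds, then $c_2(E)$ is algebraic by GAGA. Conversely, if $\gamma$ is algebraic, then $\gamma+b[\omega]^2$ is the class of an effective cycle $Z=\sum k_jZ_j$ for some integer $b$. The element $-\sum k_j[\mathcal O_{Z_j}]$ of topological $K$-theory has $c_1=0$ and $c_2=[Z]$ (see \cite{AH}). A bundle in this stable class satisfies (\ref{classes}) with $\cE$ trivial. This proves the following.

\head{Corollary 4.} {\it Let $M$ be projective and let $[\omega]$ be the class of an ample line bundle. A class $\gamma\in H^4(M,\Z)$ is algebraic if and only if there are an integer $b$ and a smooth Hermitian bundle $E$ with $c_1(E)=0$ and $c_2(E)=\gamma+b[\omega]^2$ such that}
\[
\inf_A\|F_A\|_{L^2}^2=8\pi^2\int_Mc_2(E)\wedge\Omega .
\]

So the Hodge conjecture in codimension two is equivalent to a statement about the value of the Yang-Mills infimum, whether or not the infimum is attained. We make no claim about the conjecture itself. In the other direction, Koll\'ar's hypersurfaces in $\mathbb P^4$ with non-algebraic integral classes \cite{Kol} carry bundles with Chern classes of Hodge type and arbitrarily large $c_2\cdot[\omega]$ for which the infimum is strictly larger than $\mathcal T(E)$.

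Most of the proof does not use the complex structure. Let $M$ be a closed oriented Riemannian manifold of dimension $m\ge4$. Let $\Omega$ be a closed $(m-4)$-form and $P$ a bundle map from $\Lambda^2$ to a Euclidean bundle such that
\begin{equation}\label{Om}
|f|^2dv+f\wedge f\wedge\Omega=|Pf|^2dv\qquad\text{for all real 2-forms }f .
\end{equation}
In the K\"ahler case $m=2n$ and $Pf=(\Lambda_\omega f,2f^{0,2})$. On manifolds with holonomy $G_2$ or $Spin(7)$, $PF_A=0$ is the instanton equation of \cite{DT}.

\head{Theorem 5.} {\it Let $A_i$ be unitary connections on $E$ with $\|PF_{A_i}\|_{L^2}\to0$. After passing to a subsequence, there is a closed set $\Sigma$ with $\cH^{m-4}(\Sigma)<\infty$ such that $A_i$ converges on $M\setminus\Sigma$ to a smooth connection $A$ with $PF_A=0$, and $F_{A_i}-u_iF_Au_i^*\to0$ in $L^2_{loc}(M\setminus\Sigma)$. Moreover
\[
|F_{A_i}|^2dv\to|F_A|^2dv+8\pi^2\|T\|,\qquad q(A_i)\to q(A)+T,
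\]
where $T$ is an integer rectifiable $(m-4)$-current on $\Sigma$ calibrated by $\Omega$.}

\medskip

For exact solutions with $\theta_i=0$, Theorems 2 and 5 go back to Uhlenbeck, Nakajima \cite{Na} and Tian \cite{Ti}; see also \cite{GSTW}, \cite{CW}. In real dimension four, minimizing sequences were treated by Sedlacek \cite{Se} and Taubes \cite{Ta}. In higher dimensions, an error that is small only in $L^2$ allows each $A_i$ to contain any number of small bubbles. So neither Uhlenbeck's gauge theorem \cite{U} nor its Morrey space versions \cite{MR}, \cite{TT} apply. Petrache-Rivi\`ere \cite{PR} and Caniato-Rivi\`ere \cite{CR} study the supercritical problem in classes of weak connections, without fixing the topological type of the bundle.

We replace Coulomb gauges by harmonic frames. These may degenerate, but they satisfy an $L^4$ gradient estimate in every dimension with no smallness assumption. They are therefore invertible on most 3-dimensional faces, and concentration of curvature on a 4-cell is measured by an integer. Several ingredients are borrowed. Averaging of radial gauges appears in \cite{TT}. The use of generic skeleta follows White \cite{W} and Hang-Lin \cite{HL}, the bounded variation of slices is from \cite{JS} and \cite{AK}, and the study of defect measures is modelled on Lin \cite{Lin}. For the converse we insert instantons along a cycle, as in \cite{Ta} and \cite{Br}, and apply a Federer-Fleming deformation.

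Section 2 contains the estimates for harmonic frames and a decay lemma. Theorems 2 and 5 are proved in Section 3, and Theorem 1 in Section 4.

\section{Analytic preliminaries and basic estimates}

We use the norm $|a|^2=\tr(aa^*)$, write $1$ for the identity, and write $\|\cdot\|_p$ for $L^p$ norms. From (\ref{Om}) we get
\begin{equation}\label{id}
|F_A|^2dv=8\pi^2q(A)\wedge\Omega+|PF_A|^2dv .
\end{equation}
Taking $f=e^{12}\pm e^{34}$ in (\ref{Om}) shows that $\Omega$ has comass at most one. Taking $f$ decomposable gives $|Pf|=|f|$, so the operator $(Pd,d^*)$ on 1-forms has injective symbol. For orthonormal vectors we also have
\begin{equation}\label{comass}
8\pi^2|q(A)(e_1,e_2,e_3,e_4)|\le|F_A|^2 .
\end{equation}

A metric on the locally free part of a reflexive sheaf is called admissible if $F\in L^2$ and $\Lambda_\omega F\in L^\infty$. We need two known results.

\medskip

(A) (\cite[Theorem 2]{BS}.) A Hermitian holomorphic bundle with $F\in L^2$, defined outside a closed set of finite $\cH^{2n-4}$-measure in a K\"ahler manifold, extends to a reflexive sheaf. If $\Lambda_\omega F$ is also bounded, then local sections of this sheaf have locally bounded norm, and the metric is in $W^{2,p}_{loc}$ for all $p<\infty$ where the sheaf is locally free.

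(B) (\cite{BS}, \cite{BiS}.) A reflexive Higgs sheaf on a compact K\"ahler manifold has an admissible Hermitian-Einstein metric if and only if it is polystable.

\medskip

In the next lemma the unit ball $B_1\subset\R^m$ carries a metric $C^2$-close to the Euclidean one.

\head{Lemma 6.} {\it Let $A$ be a unitary connection on a bundle $E$ over $\overline B_1$, with curvature $F$. There is a smooth homomorphism $u:\C^r\to E$ of operator norm at most one, with $\nabla^*\nabla u=0$ and $u^*u=1$ on $\partial B_1$, such that
\begin{equation}\label{frame}
\int_{B_1}\big(|\nabla u|^2+|u^*u-1|^2\big)+\int_{B_{3/4}}\big(|\nabla^2u|^2+|\nabla u|^4\big)\le C\int_{B_1}|F|^2 .
\end{equation}
For concentric balls $B_{t\rho}\subset B_\rho\subset B_1$ we have}
\begin{equation}\label{camp}
\int_{B_{t\rho}}|\nabla u|^2\le Ct^m\int_{B_\rho}|\nabla u|^2+C_t\rho^2\int_{B_\rho}|F|^2 .
\end{equation}

\head{Proof.} For $y\in B_1$ let $e_y$ be a unitary frame that is parallel along the segments from $y$. Then
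\[
|\nabla e_y|(x)\le C\int_0^1|F|((1-t)y+tx)\,dt .
\]
We square and integrate in $x$ and $y$, integrating first in $x$ if $t\ge\frac12$ and first in $y$ otherwise. This gives a unitary frame $e$ with $\|\nabla e\|_2\le C\|F\|_2$.

Let $u$ be the solution of $\nabla^*\nabla u=0$ with $u=e$ on $\partial B_1$. For $v\in\C^r$ the function $|uv|^2$ is subharmonic, so $|uv|\le|v|$. Also $\|\nabla u\|_2\le\|\nabla e\|_2$, and the Poincar\'e inequality bounds $\|u^*u-1\|_2$.

Let $\varphi$ be a cut-off function equal to one on $B_{3/4}$. Put $I_2=\int\varphi^4|\nabla^2u|^2$ and $I_4=\int\varphi^4|\nabla u|^4$. Since $u$ is bounded and harmonic, integration by parts gives
\[
I_4\le C\int\varphi^4|\nabla u|^2|\nabla^2u|+C\int\varphi^3|\nabla u|^3\le CI_4^{1/2}\big(I_2^{1/2}+\|\nabla u\|_2\big).
\]
We have $d_A(\nabla u)=Fu$ and $d_A^*(\nabla u)=0$. So the Weitzenb\"ock formula for the 1-form $\varphi^2\nabla u$ gives
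\[
I_2\le C\|F\|_2^2+C\|\nabla u\|_2^2+C\int\varphi^4|F||\nabla u|^2\le C\|F\|_2^2+C\|F\|_2I_4^{1/2}.
\]
Hence $I_4\le C\|F\|_2^2+C\|F\|_2I_4^{1/2}$, and (\ref{frame}) follows.

On $B_\rho$ choose in the same way a unitary frame $e$ whose connection form $a$ satisfies $\|a\|_2\le C\rho\|F\|_2$. Write $u=ev$, and let $v_0$ be the harmonic matrix function with the boundary values of $v$. Both $v$ and $v_0$ are bounded by $\sqrt r$. From $\|\nabla u\|_2\le\|\nabla(ev_0)\|_2$ we get $\|dv\|_2\le\|dv_0\|_2+C\|a\|_2$. Therefore
\[
\|d(v-v_0)\|_2^2=\|dv\|_2^2-\|dv_0\|_2^2\le C\|a\|_2\|dv\|_2 .
\]
Together with $\int_{B_{t\rho}}|dv_0|^2\le Ct^m\|dv\|_2^2$ and Young's inequality, this gives (\ref{camp}). \done

\head{Lemma 7.} {\it Let $\{W_\alpha\}$ be a locally finite open cover of $W$, and suppose that $A_i$ converges to $A^\alpha$ on $W_\alpha$ by means of $u_i^\alpha$. Then a subsequence converges on $W$ to a connection $A$ that is identified with $A^\alpha$ on $W_\alpha$, and $u_i-u_i^\alpha\to0$ in $L^2_{loc}(W_\alpha)$.}

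\head{Proof.} The maps $(u_i^\alpha)^*u_i^\beta$ are locally bounded, and their covariant derivatives tend to zero in $L^2_{loc}$. A subsequence converges in $L^2_{loc}$ to parallel maps $g^{\alpha\beta}$. The ranks are equal, so $u_i^\alpha(u_i^\alpha)^*\to1$ in measure. Hence the $g^{\alpha\beta}$ form a unitary cocycle, and $u_i^\beta-u_i^\alpha g^{\alpha\beta}\to0$ in $L^2_{loc}$. We glue with this cocycle and set $u_i=\sum\varphi_\alpha u_i^\alpha$ for a partition of unity $\varphi_\alpha$. On $W_\beta$,
\[
\nabla u_i=\sum\varphi_\alpha\nabla u_i^\alpha+\sum d\varphi_\alpha\,(u_i^\alpha-u_i^\beta),
\]
and (\ref{conv}) follows. \done

Let $W\subset U$ be open sets in a manifold, $\sigma$ an oriented 4-simplex or 4-cube, and $\Xi$ an open subset of a Euclidean space. A {\it family of cells} is a smooth map $\phi:\Xi\times\sigma\to U$ such that $\phi(\cdot,p)$ is a submersion for each $p$ and $\phi(\Xi\times\partial\sigma)\subset W$. We write $\sigma_\xi$ for the cell $\phi(\xi,\cdot)$. The translates of a cube in $\R^m$ are the basic example.

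\head{Lemma 8.} {\it Let $A_i$, $A_i'$ be unitary connections on rank $r$ bundles $E_i$, $E_i'$ over $U$. Let $u_i:E_i'\to E_i$ be smooth homomorphisms over $W$, and let $0<\varepsilon_i\le1$. Assume that $\|F_{A_i}\|_2+\|F_{A'_i}\|_2=O(\varepsilon_i)$ on compact subsets of $U$, and that on compact subsets of $W$
\[
\sup|u_i|\le C,\quad\|u_i^*u_i-1\|_2\to0,\quad\|\nabla u_i\|_2=o(\varepsilon_i),\quad\|\nabla u_i\|_4^2=O(\varepsilon_i).
\]
For a family of cells put $f_i(\xi)=\int_{\sigma_\xi}(q(A_i)-q(A_i'))$. Then the following hold locally in $\Xi$.

{\rm(1)} $\varepsilon_i^{-2}f_i$ is bounded in $W^{1,1}$, hence precompact in $L^1$.

{\rm(2)} Outside a set of $\xi$ whose measure tends to zero, $u_i$ is invertible along $\partial\sigma_\xi$.

{\rm(3)} Let $d_i(\xi)\in\Z$ be the second Chern number of the bundle over $S^4$ obtained by gluing $E_i|_{\sigma_\xi}$ to $E'_i|_{\sigma_\xi}$ with $u_i$. Then $\varepsilon_i^{-2}(f_i-d_i)\to0$ in measure.}

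\head{Proof.} Since $\phi(\cdot,p)$ is a submersion, the local average in $\xi$ of the integral of a function $G\geq0$ over $\sigma_\xi$ is bounded by $C\int G$, taken over a compact subset of $U$. The same holds for $\partial\sigma_\xi$, with a compact subset of $W$. By Stokes' theorem,
\begin{equation}\label{stokes}
|df_i|(\xi)\le C\int_{\partial\sigma_\xi}\big(|F_{A_i}|^2+|F_{A_i'}|^2\big).
\end{equation}
This gives (1).

Let $w_i=|u_i^*u_i-1|$, so that $|dw_i|\le C|\nabla u_i|$. On a 3-dimensional face the embedding $W^{1,4}\subset C^0$ is compact. Hence $\sup w_i\le\delta\|dw_i\|_4+C_\delta\|w_i\|_2$ there, for every $\delta>0$. Averaging in $\xi$, we see that $\sup_{\partial\sigma_\xi}w_i\to0$ in measure. This gives (2).

Suppose that $w_i\le\frac12$ on $\partial\sigma_\xi$, and put $a=u_i^{-1}\nabla u_i$. The Chern-Simons formula gives
\[
f_i(\xi)-d_i(\xi)=\frac1{8\pi^2}\int_{\partial\sigma_\xi}\tr\Big(a\wedge(u_i^{-1}F_{A_i}u_i+F_{A_i'})-\tfrac13a\wedge a\wedge a\Big).
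\]
The integral of its absolute value over such $\xi$ is at most
\[
C\|\nabla u_i\|_2\big(\|F_{A_i}\|_2+\|F_{A_i'}\|_2+\|\nabla u_i\|_4^2\big)=o(\varepsilon_i^2).
\]
This gives (3). \done

The main estimate concerns a single connection, which is not assumed to satisfy any equation. Put $\tau=4^{-m-1}$.

\head{Lemma 9.} {\it There are $\varepsilon_0,s_0,K>0$, depending only on $M,\Omega,P$ and $r$, with the following property. If $s\le s_0$ and a unitary connection of rank $r$ over a closed geodesic ball $B_s$ satisfies $s^{4-m}\int_{B_s}|F|^2\le\varepsilon_0$, then}
\[
\int_{B_{\tau s}}|F|^2\le\tfrac12\tau^{m-\frac12}\int_{B_s}|F|^2+K\int_{B_s}|PF|^2 .
\]

\head{Proof.} Note that $\frac12\tau^{m-\frac12}=(2\tau)^m$. Suppose that the lemma fails, and rescale the balls to unit size in normal coordinates. We obtain structures $(g_i,\Omega_i,P_i)$ on $B_1$ that converge to one with constant coefficients, $(g_0,\Omega_0,P_0)$. We also obtain connections $A_i$, with curvatures $F_i$, such that
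\begin{equation}\label{contra}
\varepsilon_i=\|F_i\|_2\to0,\qquad\|P_iF_i\|_2=o(\varepsilon_i),\qquad\int_{B_\tau}|F_i|^2>(2\tau)^m\varepsilon_i^2 .
\end{equation}
Let $u_i$ be given by Lemma 6, and put $\alpha_i=u_i^*\nabla u_i$. By (\ref{frame}), a subsequence of $\alpha_i/\varepsilon_i$ converges on $B_{3/4}$ to some $\alpha$, weakly in $W^{1,2}$ and strongly in $L^2$.

The functions $(u_i^*u_i-1)/\varepsilon_i$ are bounded in $W^{1,2}_0(B_1)$. Their Laplacians $2\varepsilon_i^{-1}\sum_k(\nabla_ku_i)^*\nabla_ku_i$ tend to zero in $L^1$. So they tend weakly to zero. Since $d(u_i^*u_i)=\alpha_i+\alpha_i^*$, the form $\alpha$ is skew-Hermitian. The identity
\begin{equation}\label{curv}
u_i^*F_iu_i=d\alpha_i-(\nabla u_i)^*\wedge\nabla u_i
\end{equation}
shows that $u_i^*F_iu_i/\varepsilon_i\to\beta=d\alpha$ weakly in $L^2(B_{3/4})$. Thus $\|\beta\|_2\le1$ and $P_0\beta=0$. Polarizing (\ref{Om}) gives $*\beta=-\beta\wedge\Omega_0$, so $\beta$ is harmonic.

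Choose smooth skew-Hermitian forms $b_i\to\alpha$ in $W^{1,2}(B_{3/4})$ with $\varepsilon_i\sup|b_i|^2\to0$. Let $A_i'=d+\varepsilon_ib_i$ on the trivial bundle. Then $F_{A_i'}/\varepsilon_i\to\beta$ in $L^2$. The covariant derivative of $u_i$ with respect to $A_i'$ and $A_i$ is
\[
\nabla u_i-\varepsilon_iu_ib_i=(1-u_iu_i^*)\nabla u_i+u_i(\alpha_i-\varepsilon_ib_i).
\]
By (\ref{frame}) and Kato's inequality, $|\nabla u_i|/\varepsilon_i$ is precompact in $L^2(B_{3/4})$. Also $1-u_iu_i^*$ is bounded and tends to zero in measure. So this derivative is $o(\varepsilon_i)$ in $L^2$. The square of its $L^4$ norm is $O(\varepsilon_i)$.

We can therefore apply Lemma 8 to the translates of any small coordinate 4-cube. Since $f_i\to0$ in $L^1$, the integers $d_i$ vanish outside sets of measure tending to zero. Hence $\varepsilon_i^{-2}f_i\to0$ in measure, and so in $L^1_{loc}$. It follows that any weak limit of $\varepsilon_i^{-2}(q(A_i)-q(A_i'))$ has zero convolution with all small coordinate cubes, and so vanishes. By (\ref{id}),
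\[
\varepsilon_i^{-2}|F_i|^2dv\to\tr(\beta\wedge\beta)\wedge\Omega_0=|\beta|^2dv\qquad\text{on }B_{3/4}.
\]
As $|\beta|^2$ is subharmonic, $\int_{B_\tau}|\beta|^2\le(4\tau/3)^m$. This contradicts (\ref{contra}). \done

\section{Proof of Theorems 2 and 5}

We prove the two theorems together. For Theorem 5 one sets $\theta_i=0$ and omits Steps 1 and 6. We write $F_i=F_{A_i}$ and pass to subsequences freely.

\head{Step 1. The Higgs fields.} Put $N(\theta)=\I\Lambda_\omega[\theta,\theta^*]$, $N_i=N(\theta_i)$ and $e_i=\I\Lambda_\omega F_i+N_i-\lambda$. On sections of a Hermitian bundle over a K\"ahler manifold we have $\nabla^*\nabla=2\dbar^*\dbar+\I\Lambda_\omega F$. This identity does not require integrability. We apply it to $\theta_i$, as a section of $\operatorname{End}E\otimes\Lambda^{1,0}$. Since $\tr N_i=0$,
\[
\langle[\I\Lambda_\omega F_i,\theta_i],\theta_i\rangle=\langle\I\Lambda_\omega F_i,N_i\rangle=-|N_i|^2+\langle e_i,N_i\rangle .
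\]
Thus, for every smooth real function $\varphi$,
\begin{equation}\label{boch}
\begin{split}
\frac12\int|\theta_i|^2\Delta\varphi={}&\int\varphi\big(|\nabla\theta_i|^2+|N_i|^2+\Ric(\theta_i,\theta_i)\big)\\
&-\int\varphi\langle e_i,N_i\rangle-2\operatorname{Re}\int\langle\dbar\theta_i,\dbar(\varphi\theta_i)\rangle .
\end{split}
\end{equation}
Taking $\varphi=1$ gives
\begin{equation}\label{thetabd}
\|\nabla\theta_i\|_2^2+\|N_i\|_2^2\le C\big(\|\theta_i\|_2^2+\cD(A_i,\theta_i)\big).
\end{equation}
So the second line of (\ref{boch}) tends to zero, and $|\theta_i|$ is precompact in $L^2$. The functions $|\theta_i|^2$ and $\Ric(\theta_i,\theta_i)$ are bounded in $W^{1,1}$. Let $w$ and $w'$ be their $L^1$ limits, so that $|w'|\le Cw$. Let $\nu'$ be the weak limit of $(|\nabla\theta_i|^2+|N_i|^2)dv$. Then
\begin{equation}\label{limboch}
\tfrac12\Delta w=\nu'+w' .
\end{equation}
In particular $\Delta w\ge-Cw$. Hence $w\le e^Ce^{\Delta}w$, where $e^\Delta$ is the heat operator at time one, and $w$ is bounded. Testing (\ref{limboch}) with a cut-off function gives $\nu'(B_s)\le Cs^{m-2}$ for all balls. Finally, $|PF_i|^2\le C(1+|N_i|^2)$ up to a term that tends to zero in $L^1$.

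\head{Step 2. The concentration set.} In both theorems $PF_i$ is now bounded in $L^2$. Integrating (\ref{id}) shows that $F_i$ is bounded in $L^2$. Let $\mu$, $\nu$ and $Q$ be the weak limits of $|F_i|^2dv$, $|PF_i|^2dv$ and $q(A_i)$. Then $Q$ is a closed current, and
\begin{equation}\label{limid}
\mu=8\pi^2Q\wedge\Omega+\nu,\qquad\|Q\|\le C\mu,\qquad\nu(B_s)\le Cs^{m-2}.
\end{equation}
Put $\mathsf e(x,s)=s^{4-m}\mu(B_s(x))$. We apply Lemma 9 on slightly smaller balls and pass to the limit. If $s\le s_0$ and $\mathsf e(x,s)<\varepsilon_0$, this gives
\begin{equation}\label{decay}
\mu(B_{\tau s}(x))\le\tfrac12\tau^{m-\frac12}\mu(B_s(x))+K\nu(B_s(x)).
\end{equation}
In particular $\mathsf e(x,\tau s)\le\frac12\tau^{7/2}\mathsf e(x,s)+Cs^2$, which can be iterated when $s$ is small. Define
\[
\Sigma=\{x:\ \liminf_{s\to0}\mathsf e(x,s)\ge2^{4-m}\varepsilon_0\}.
\]
If $x\notin\Sigma$, there are arbitrarily small $s$ such that $\mathsf e(y,s)<\varepsilon_0$ for all $y\in B_s(x)$. Iteration then gives
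\begin{equation}\label{morrey}
\mu(B_\rho(y))\le C\rho^{m-2}\qquad\text{for $y$ near $x$ and small $\rho$.}
\end{equation}
So $\Sigma$ is closed. Vitali's covering lemma gives $\cH^{m-4}(\Sigma)\le C\mu(M)$, and then $\nu(\Sigma)=0$ by (\ref{limid}).

\head{Step 3. The limit outside $\Sigma$.} Let $x\notin\Sigma$, and rescale a small ball $B_s(x)$ to unit size. By (\ref{morrey}), the rescaled measure satisfies $\mu(B_\rho)\le Cs^2\rho^{m-2}$ for all $B_\rho\subset B_2$. Let $u_i$ be given by Lemma 6, and put $h_i=u_i^*u_i$ and $\alpha_i=u_i^*\nabla u_i$. On $B_{3/4}$ we may assume that $\alpha_i\to\alpha$ weakly in $W^{1,2}$, and that $\alpha_i\to\alpha$ and $h_i\to h$ strongly in $L^2$. We have $dh=\alpha+\alpha^*$ and $\|h-1\|_2\le Cs$.

Iterating (\ref{camp}) for the quantity $\limsup_i\int_{B_\rho(y)}|\nabla u_i|^2$, we find for every $\gamma>0$
\begin{equation}\label{alpha}
\int_{B_\rho(y)}|\alpha|^2\le C_\gamma s^2\rho^{m-\gamma}\qquad(y\in B_{1/2},\ \rho\le\tfrac14).
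\end{equation}
By Morrey's lemma $h$ is continuous, and $|h-1|\le\frac12$ on $B_{1/4}$ if $s$ is small. Moreover $\alpha\in L^p(B_{1/4})$ for every $p<\infty$. Indeed, the difference of the mollifications of $\alpha$ at scales $2^{-j}$ and $2^{-j-1}$ is $O(2^{j\gamma/2})$ in $L^\infty$ by (\ref{alpha}), and $O(2^{-j})$ in $L^2$. These differences are summable in $L^p$ when $\gamma<4/p$.

On $B_{1/4}$ define $A=h^{-1}\alpha$. Since $dh=hA+A^*h$, this is a unitary connection on $(\C^r,h)$. Where $h_i$ is invertible we have $\nabla u_i=u_ih_i^{-1}\alpha_i$. So $\nabla u_i-u_iA\to0$ in measure, and therefore in $L^2$, because it is bounded in $L^4$. By (\ref{curv}),
\[
u_i^*F_iu_i\to d\alpha-A^*\wedge hA=hF_A\qquad\text{weakly in }L^2 .
\]

The forms $\Theta_i=u_i^*\theta_iu_i$ are bounded in $W^{1,4/3}$ and dominated by $|\theta_i|$. So they converge in $L^2$ to some $\Theta$, which is bounded because $w$ is. Put $\theta=h^{-1}\Theta$. Then $u_i^*(\nabla\theta_i)u_i\to h\nabla_A\theta$ weakly in $L^2$, by the Leibniz rule. Also $u_i^*(\theta_i\wedge\theta_i)u_i\to h\,\theta\wedge\theta$ and $u_i^*N_iu_i\to hN(\theta)$ in measure, and hence weakly in $L^2$. Here $N(\theta)$ is formed with the metric $h$. So $(A,\theta)$ satisfies (\ref{HS}), or $PF_A=0$ in the case of Theorem 5.

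These equations and $\nabla^*\nabla u_i=0$ give the system
\[
P\,d\alpha=P(hF_A+A^*\wedge hA),\qquad d^*\alpha=-\sum_kA_k^*hA_k,\qquad dh=\alpha+\alpha^* .
\]
Here $P(hF_A)$ is a smooth function of $h$ and $\Theta$, and $\dbar\Theta$ is bilinear in $A$ and $\Theta$. The operators $(Pd,d^*)$ and $\dbar$ have injective symbols, and the right hand sides lie in every $L^p$. By elliptic regularity and induction, $h$, $\alpha$ and $\Theta$ are smooth.

Thus $A_i$ converges to $A$ near $x$ in the sense of (\ref{conv}). By Lemma 7 we obtain a smooth solution $(A,\theta)$ on a Hermitian bundle $E_\infty$ over $M\setminus\Sigma$, with $\theta$ bounded, and maps $u_i:E_\infty\to E$ satisfying (\ref{conv}). From now on adjoints refer to the metric of $E_\infty$. We have $\theta_i-u_i\theta u_i^*\to0$ in $L^2_{loc}$.

\head{Step 4. No energy is lost outside $\Sigma$.} Suppose that $X_i$ is bounded in $L^2$ and that $u_i^*X_iu_i$ converges weakly to a smooth $X$. Expanding the square gives
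\begin{equation}\label{lsc}
\int\varphi|X_i-u_iXu_i^*|^2=\int\varphi|X_i|^2-\int\varphi|X|^2+o(1)
\end{equation}
for $\varphi\in C_c(M\setminus\Sigma)$. The smooth limit satisfies (\ref{boch}) without its second line. Comparing with (\ref{limboch}), we get $\nu'=(|\nabla\theta|^2+|N(\theta)|^2)dv$ outside $\Sigma$. By (\ref{lsc}), neither $|\nabla\theta_i|^2$ nor $|N_i|^2$ can then lose mass in the limit. Therefore $\nu=|PF_A|^2dv$ on $M\setminus\Sigma$. For Theorem 5 this is trivial.

In particular $\nu(B_s)\le Cs^m$, and (\ref{decay}) improves (\ref{morrey}) to
\begin{equation}\label{better}
\mu(B_\rho)\le C\rho^{m-\frac12}\qquad\text{locally in }M\setminus\Sigma .
\end{equation}
In a chart of $M\setminus\Sigma$, apply Lemma 8 with $\varepsilon_i=1$ and $A_i'=A$ to the translates of a coordinate 4-cube of side $\ell$. The limit $f$ of $f_i$ takes integer values. By (\ref{stokes}) and (\ref{better}), the total variation of $f$ on a ball of radius $\rho$ is at most $C\rho^{m-\frac12}$. By Campanato's criterion $f$ is continuous, and so locally constant. The mean of $|f|$ over a ball of radius $\ell$ is at most $C\ell^{4-m}\ell^{m-\frac12}$. Hence $f=0$ when $\ell$ is small.

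As in Lemma 9, it follows that $Q=q(A)$ on $M\setminus\Sigma$. By (\ref{id}) and (\ref{limid}), $\mu=|F_A|^2dv$ there. Now (\ref{lsc}) gives $F_i-u_iF_Au_i^*\to0$ in $L^2_{loc}$.

\head{Step 5. The current on $\Sigma$.} Let $T=Q-q(A)$. This is the restriction of $Q$ to $\Sigma$, and $\mu|_\Sigma=8\pi^2T\wedge\Omega$. Since $Q$ is a normal current of dimension $m-4$, the measure $\|Q\|$ vanishes on sets of zero $(m-4)$-dimensional integral geometric measure \cite[4.1.21, 4.2.14]{F}. By the structure theorem \cite[3.3.13]{F}, $\Sigma$ is the union of such a set and a countably rectifiable set $\Gamma$. Hence $T$ and $\mu|_\Sigma$ are absolutely continuous with respect to $\cH^{m-4}|_\Gamma$.

At $\cH^{m-4}$-almost every $x\in\Gamma$, the set $\Gamma$ has a tangent plane $V$, the densities of $T$ and $\mu|_\Sigma$ have Lebesgue points, and $|F_A|^2dv$ has zero $(m-4)$-density. Write $V=\{z_1=\dots=z_4=0\}$ in normal coordinates. The blow-ups of $\mu$ and $Q$ at $x$ converge to $\vartheta\,\cH^{m-4}|_V$ and $\chi\,\cH^{m-4}|_V$, where $\vartheta\geq0$ and $\chi$ is a constant 4-form. The second limit is closed, so $\chi\wedge dz_j=0$ for $1\leq j\leq4$. Thus $\chi=\kappa\,dz_1\wedge\dots\wedge dz_4$ for some $\kappa\in\R$.

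By a diagonal argument there are rescalings $\widetilde A_j$ of the $A_i$, defined on $B_1$, whose energy measures and forms $q(\widetilde A_j)$ converge to these two limits. Their energy tends to zero locally on $B_1\setminus V$. By Lemmas 6 and 7, they converge there to a flat connection. This connection is trivial, because $B_1\setminus V$ is simply connected. Apply Lemma 8, with $A_j'$ trivial on $B_1$, to small translates of a small cube normal to $V$ and centered at the origin. The functions $f_j$ converge to $\kappa$, so $\kappa\in\Z$.

By (\ref{comass}) we have $8\pi^2|\kappa|\le\vartheta$. On the other hand $\vartheta=8\pi^2*(\chi\wedge\Omega)\le8\pi^2|\kappa|$. So equality holds in both places. Hence $T$ is integer rectifiable and calibrated by $\Omega$, and $\mu|_\Sigma=8\pi^2\|T\|$. This proves Theorem 5.

\head{Step 6. The sheaf, the cycle and the Chern classes.} In the K\"ahler case $E_\infty$ is a holomorphic bundle with $F_A\in L^2$. Also $\I\Lambda_\omega F_A=\lambda-N(\theta)$ is bounded. By (A), $E_\infty$ extends to a reflexive sheaf $\cE$. Since $\cH^{2n-2}(\Sigma)=0$, the field $\theta$ extends holomorphically over the locally free part \cite{Sh}, and then over $S_0$ by reflexivity. By (A), applied to $\cE$ and its dual, the metric is nondegenerate and in $W^{2,p}_{loc}$ on $M\setminus S_0$. The Hermitian-Einstein equation makes it smooth there. By (B), $(\cE,\theta)$ is polystable.

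On $M\setminus S_0$ the form $q(A)$ is smooth and closed. So $T$ is a closed integer rectifiable current there, and it is positive because it is calibrated by $\Omega$. By King's theorem \cite{Ki}, it is an effective analytic cycle of dimension $n-2$. Since $\dim S_0\le n-3$, the Remmert-Stein theorem extends it to a cycle $Z$ on $M$. We have $T=Z$ on all of $M$, because $\cH^{2n-4}(S_0)=0$. Outside $Y=S_0\cup|Z|$ the measure $\mu$ is smooth, so $\Sigma\subset Y$. This proves (1) and (2) of Theorem 2.

It remains to prove (\ref{classes}). Choose a smooth triangulation of $M$. Let $\phi_\xi$ be the composition of the time $\xi_k$ flows of finitely many vector fields that span every tangent space. By Sard's theorem there is a small ball $\Xi$ of parameters for which all moved simplices of dimension at most four are transverse to a stratification of $Y$. Then the 3-skeleton misses $Y$, the 4-skeleton misses $S_0$ and the singular points of $|Z|$, and the intersection numbers $\sigma_\xi\cdot Z$ of the 4-simplices do not depend on $\xi\in\Xi$.

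Apply Lemma 8 with $U=M\setminus S_0$, $W=M\setminus Y$, $A_i'=A$ and $\varepsilon_i=1$. Since $q(A_i)-q(A)\to Z$, the functions $f_i$ converge to $\sigma_\xi\cdot Z$. So for large $i$ there is a $\xi$ such that $u_i$ is an isomorphism over the moved 3-skeleton $M^3$, and $d_i=\sigma_\xi\cdot Z$ for every 4-simplex. On the 4-skeleton $M^4$, the difference $[E]-[\cE]$ therefore comes from the element of $K(M^4,M^3)$ given by these integers. That element has $c_1=0$ and $c_2=[Z]$. Thus (\ref{classes}) holds on $M^4$. The restriction $H^k(M,\Z)\to H^k(M^4,\Z)$ is injective for $k\le4$, so it holds on $M$. \done

\head{Remark 10.} If $H^0(M,\operatorname{Sym}^k\Omega^1_M)=0$ for $1\le k\le r$, then $\cD(A_i,\theta_i)\to0$ implies that $\|\theta_i\|_2$ is bounded. Suppose not, and put $\psi_i=\theta_i/\|\theta_i\|_2$. By (\ref{thetabd}), $\nabla\psi_i$ is bounded in $L^2$, and $\dbar\psi_i$, $\psi_i\wedge\psi_i$ and $N(\psi_i)$ tend to zero in $L^2$. Dividing (\ref{boch}) by $\|\theta_i\|_2^2$, we see as in Step 1 that $|\psi_i|^2$ converges in $L^1$ to a bounded function $w\ne0$.

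Let $\zeta$ be a cut-off function equal to one on $[0,1+\sup w]$. The sections $\zeta(|\psi_i|^2)\tr\psi_i^k$ are bounded in $W^{1,2}$, and their $\dbar$-derivatives tend to zero in $L^1$. Their limits are holomorphic, and so vanish. Commuting matrices with $N=0$ are normal, so they vanish if the traces of all their powers do. Hence $\psi_i\to0$ in measure, which is a contradiction.

\section{Proof of Theorem 1}

One implication is contained in Theorem 2. For the other, let $(\cE,\theta)$ and $Z$ satisfy (\ref{classes}). Let $A$ be the Chern connection of the metric given by (B). Its Einstein constant is $\lambda$, because $c_1(\cE)=c_1(E)$. By (A), applied to $\operatorname{End}\cE\otimes\Omega^1_M$, the field $\theta$ is bounded. Given $\eta>0$, we construct a smooth pair on $E$ with $\cD\le C\eta$ whose Higgs field is bounded by $\sup|\theta|$. We use the following statement, which is proved at the end.

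\head{Claim.} {\it Let $S\subset M$ be compact with $\cH^{m-4}(S)=0$, and let $U$ be an open neighborhood of $S$. Let $A$ be a smooth unitary connection of finite energy on $E|_{M\setminus S}$. For every $\eta>0$ there is a smooth unitary connection $\widehat A$ on $E$, equal to $A$ outside $U$, such that
\[
\int_U|F_{\widehat A}|^2\le C\int_U|F_A|^2+\eta ,
\]
where $C$ depends only on $M$.}

\medskip

By \cite{Lo}, $M$ has a triangulation whose open simplices are real analytic submanifolds and in which $S_0$, $|Z|$ and the singular set of $|Z|$ are subcomplexes. Let $S$ be the $(m-5)$-skeleton. Then $S_0\subset S$, $\cH^{m-4}(S)=0$, and $M\setminus S$ has the homotopy type of a 4-complex. The set $|Z|\setminus S$ is a closed complex submanifold of $M\setminus S$, and its components are open simplices.

The set $S\cup|Z|$ has zero capacity. So there is a smooth function $\zeta:M\to[0,1]$ that vanishes on a neighborhood $U_0$ of this set, with $\|d\zeta\|_2+\|1-\zeta\|_2$ as small as we wish. We choose it so that $\cD(A,\zeta\theta)\le\eta$ and $\operatorname{Vol}U_0\le\eta$. From now on we change only the connection, and only inside $U_0$. There the integrand of $\cD$ is at most $C(1+|PF|^2)$.

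Let $\Delta$ be a component of $|Z|\setminus S$, with multiplicity $k$. We need a smooth $\mathfrak{su}(2)$-valued form $b$ on $\R^4\setminus\{0\}$ with the following properties. It vanishes outside the unit ball, it extends smoothly over $0$ after a gauge transformation, and
\[
\int_{\R^4}q(b)=k,\qquad\int_{\R^4}|F_b^+|^2\le\eta .
\]
Such a form is obtained by concentrating an anti-self-dual instanton of charge $k$ at the origin and cutting it off in a gauge that is regular at infinity; see \cite{DK}. We regard $\mathfrak{su}(2)$ as a subalgebra of $\mathfrak u(r)$.

Since $\Delta$ is contractible, an oriented orthonormal frame of its normal bundle gives coordinates $(y,z)\in\Delta\times\R^4$ on a tubular neighborhood. There we write $A=d+a$ in a unitary frame. Let $\rho$ be a smooth positive function on $\Delta$, and put $f(y,z)=z/\rho(y)$. Let $\chi$ be a smooth function on $\R^4$ that vanishes on the unit ball and equals one outside the ball of radius two. We replace $A$ by
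\[
A'=d+(\chi\circ f)\,a+f^*b .
\]
This agrees with $A$ for $|z|\ge2\rho$, and extends smoothly over $\Delta$ on a new bundle.

For $\rho\le|z|\le2\rho$ we have $|F_{A'}|\le C(y)/\rho$, where $C(y)$ denotes a locally bounded function on $\Delta$. For $|z|\le\rho$ we have $F_{A'}=f^*F_b$ and $\rho\,df=dz-f\,d\rho$. An anti-self-dual form on the complex normal plane is a primitive $(1,1)$-form, so it is annihilated by $P$. Hence, provided that $|d\rho|\le1$ and $\rho$ is small,
\[
\int_{|z|\le2\rho(y)}|PF_{A'}|^2dz\le C\eta+C(y)(\rho+|d\rho|).
\]
The same integral of $|F_{A'}|^2$ is at most $C(b)+C(y)\rho$. Using a partition of unity with small coefficients, we can make $\rho+|d\rho|$ smaller than any given positive continuous function on $\Delta$.

We do this for each $\Delta$, with disjoint tubes that lie in $U_0$ and are closed in $M\setminus S$. The cycle $Z$ has finite volume. So we obtain a connection $A'$ of finite energy on a bundle $E'$ over $M\setminus S$, with $\cD(A',\zeta\theta)\le C\eta$.

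The $K$-theory class $[E']-[\cE]$ is supported on $|Z|\setminus S$, and it has second Chern number $k$ on each normal disc of $\Delta$. Hence on $M\setminus S$
\[
c_1(E')=c_1(\cE)=c_1(E),\qquad c_2(E')=c_2(\cE)+[Z]=c_2(E).
\]
The map $(c_1,c_2):BU(r)\to K(\Z,2)\times K(\Z,4)$ is 5-connected for $r\ge2$. So bundles of rank $r$ over a 4-complex are determined by $c_1$ and $c_2$, and $E'$ is unitarily isomorphic to $E|_{M\setminus S}$.

Finally, we apply the Claim to $A'$ on a neighborhood $U\subset U_0$ of $S$ with $\int_U|F_{A'}|^2\le\eta$. This gives a smooth pair $(\widehat A,\zeta\theta)$ on $E$ with $\cD\le C\eta$. Only the Claim is left to prove.

\head{Proof of the Claim.} We may assume that $m\ge5$, since otherwise $S$ is empty. Embed $M$ in $\R^N$, and let $\pi$ be the retraction of a closed tubular neighborhood onto $M$.

Write $y\in\R^N$ as $y=c+t$ with $c\in\Z^N$ and $|t_j|\le\frac12$. Let $s(y)$ be the fifth smallest of the numbers $|t_j|$. For $0\le\delta<\frac12$ define
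\[
v_\delta(y)_j=\frac12\left[\frac{t_j}{\max(s(y),\delta)}\right]-t_j ,
\]
where $[\,\cdot\,]$ denotes truncation to the interval $[-1,1]$. The map $v_\delta$ is $\Z^N$-periodic and bounded. It is Lipschitz for $\delta>0$, and $|dv_\delta|\le C/\max(s,\delta)$. Where $s\ge\delta$ we have $v_\delta=v_0$, and $y+v_0(y)$ lies in the set $L$ of points with at least $N-4$ coordinates in $\Z+\frac12$. The part of the unit cube where $s<\delta$ has volume at most $C\delta^5$. In particular $s^{-4}$ is integrable on the unit cube.

Let $\varphi\in C_c^\infty(U)$ take values in $[0,1]$ and equal one near $S$, and put $G=\{\varphi>0\}$. Fix a small $\ell>0$. For $\xi\in[0,1]^N$ put $y=x/\ell+\xi$ and
\[
\Phi_{\delta,\xi}(x)=\pi\big(x+\ell\varphi(x)v_\delta(y)\big),\qquad x\in M .
\]
This map is $C^0$-close to the identity, equals the identity outside $G$, and satisfies $|d\Phi_{\delta,\xi}|\le C/\max(s(y),\delta)$.

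The set $\pi^{-1}(S)$ has zero $\cH^{N-4}$-measure, and so do its projections to the coordinate $(N-4)$-planes. Hence it misses $\ell(L-\xi)$ for almost every $\xi$. For such $\xi$ there is a neighborhood $O_\xi\subset G$ of $S$, independent of $\delta$, such that $\Phi_{\delta,\xi}(x)\notin O_\xi$ whenever $s(y)\ge\delta$. Choose any smooth unitary connection $A_\xi$ on $E$ that equals $A$ outside $O_\xi$. Then
\[
\int_G|\Phi_{\delta,\xi}^*F_{A_\xi}|^2\le CJ(\xi)+C\sup|F_{A_\xi}|^2\,\delta^{-4}\operatorname{Vol}\{x:s(y)<\delta\},
\]
where
\[
J(\xi)=\int_Gs(y)^{-4}|F_A|^2(\Phi_{0,\xi}(x))\,dv(x).
\]

The average over $\xi$ of $\delta^{-4}\operatorname{Vol}\{x:s(y)<\delta\}$ is $O(\delta)$. So this quantity tends to zero along $\delta=2^{-j}$ for almost every $\xi$. To average $J$, we use periodicity to replace the variable $\xi$ by $y$. For fixed $y$, the map $x\mapsto\pi(x+\ell\varphi(x)v_0(y))$ is a diffeomorphism $C^1$-close to the identity, and it maps $G$ into $U$. Hence
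\[
\int J(\xi)\,d\xi\le C\int_{[0,1]^N}s(y)^{-4}dy\int_U|F_A|^2\le C\int_U|F_A|^2 .
\]
We choose first $\xi$ and then $\delta>0$. This gives a Lipschitz map $\Phi$ with
\[
\int_U|\Phi^*F_{A_\xi}|^2\le C\int_U|F_A|^2+\frac\eta2 .
\]
Approximate $\Phi$ uniformly by smooth maps that equal the identity outside a compact subset of $U$, with differentials converging boundedly almost everywhere. The energy of the pull-back of $A_\xi$ converges. Parallel transport along short geodesics identifies the pulled back bundle with $E$, by an isometry that is the identity outside $U$. This gives $\widehat A$, and completes the proof of Theorem 1. \done

\end{document}
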